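\documentclass[11pt,twoside]{article}
\usepackage{amsthm,amssymb,amsmath,txfonts}
\allowdisplaybreaks
\def\rr{{\mathbb R}}
\def\bb{{\mathbb B}}
\def\cl{{\mathcal L}}
\def\cm{{\mathcal M}}
\def\ez{\varepsilon}
\def\loc{{\mathrm{loc}}}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\Large\bf Second order regularity of solutions of Poisson equations\\
in metric measure spaces without curvature bounds\footnotetext{\hspace{-0.35cm}
2020 {\it Mathematics Subject Classification}. 31E05; 30L99; 35B65; 35J15
\endgraf{\it Key words and phrases.} Cheeger derivative; Poisson equation;
harmonic coordinates; Calder\'on-Zygmund estimate; rectifiability}}
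\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
\noindent{\bf Abstract.} Let $(X,d,\mu)$ be a complete doubling metric measure
space with a $2$-Poincar\'e inequality, and let $\Delta$ be the Laplacian of an
arbitrary Cheeger derivative. Suppose that $X$ is rectifiable. It is shown that
almost all of $X$ is covered by compact sets with harmonic coordinates, in which
every solution of $\Delta u=f\in L^p$ is the restriction of a Euclidean $W^{2,p}$
function, for every $p\in(1,\infty)$. For $p\ge2$ all $W^{2,p}$ functions arise
in this way. The property characterizes rectifiability. As a consequence,
functions whose Laplacian is a measure are twice differentiable almost
everywhere. No curvature condition is assumed. In $\rr^n$ the results apply to
all symmetric uniformly elliptic operators in divergence form with measurable
coefficients, with no condition of Cordes type.
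\end{minipage}
\end{center}

\section{Introduction}

Let $(X,d)$ be a complete metric space with more than one point, and let $\mu$ be
a doubling measure on $X$. Fix $Q>2$ such that
$\mu(B(x,R))\le C(R/r)^Q\mu(B(x,r))$ whenever $0<r<R$. We assume throughout that
$X$ supports a weak $2$-Poincar\'e inequality. After a bi-Lipschitz change of the
metric, we may and do assume that $X$ is geodesic; see \cite{bb,hak}.

Cheeger \cite{ch} constructed a linear differential $D$ on the Newtonian space
$N^{1,2}(X)$ of \cite{sh}. It takes values in a finite dimensional bundle. We
equip this bundle with \emph{any} measurable inner product for which
$C^{-1}\lip u\le|Du|\le C\lip u$ almost everywhere, for all Lipschitz $u$. Let
$O\subseteq X$ be open and let $\sigma$ be a signed Radon measure on $O$. For
$u\in N^{1,2}_\loc(O)$, we write $\Delta u=\sigma$ in $O$ if
\begin{equation}\label{1.1}
-\int_O Du\cdot D\phi\,d\mu=\int_O\phi\,d\sigma
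\end{equation}
for all Lipschitz $\phi$ with compact support in $O$. We write $\Delta u=f$ when
$\sigma=f\mu$, and call $u$ harmonic when $\sigma=0$. For instance, the choice
$Du=A^{1/2}\nabla u$ on $\rr^n$ gives $\Delta=\mathrm{div}(A\nabla)$, where $A$
is any bounded, measurable, symmetric and uniformly elliptic matrix.

Solutions with bounded $f$ are H\"older continuous, and further regularity has
been obtained from hypotheses of curvature type. The next result is due to
Koskela, Rajala and Shanmugalingam \cite{krs} for $f=0$, and to Jiang \cite{j} in
general. Here $T_t$ denotes the heat semigroup.

\begin{thm}\label{t0}
Suppose that $\mu$ is Ahlfors $s$-regular, $s\ge1$, and that
\begin{equation}\label{1.2}
T_t(\phi^2)-(T_t\phi)^2\le(2t+Ct^2)\,T_t(|D\phi|^2)
\end{equation}
for all $\phi\in N^{1,2}(X)$ and all small $t>0$. If $\Delta u=f\in L^p$ with
$p>s$, then $u$ is locally Lipschitz continuous.
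\end{thm}

Without \eqref{1.2} the conclusion fails \cite{krs}; see \cite{cjks} for
conditions equivalent to the Lipschitz estimate. Second derivatives have likewise
been constructed under curvature bounds: by Perelman \cite{pe} on Alexandrov
spaces, by Honda \cite{ho} on Ricci limit spaces, using the harmonic charts of
Cheeger and Colding \cite{cc}, and by Gigli \cite{g2} on RCD spaces. Even under a
lower bound for the sectional curvature, there is no uniform $L^p$ estimate of
the Hessian for large $p$ \cite{dn}.

For measurable coefficients in $\rr^n$, the closest earlier work is that of
Owhadi and Zhang \cite{oz}. They observed that the equation takes nondivergence
form in harmonic coordinates $U$, with coefficient matrix $(DU_a\cdot DU_b)$.
They deduced $W^{2,p}$ regularity in these coordinates for some $p>2$, assuming
that this matrix satisfies a Cordes condition. As they point out, for $n\ge3$ the
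assumption can fail even when $A$ is smooth. In general the matrix is unbounded
and degenerate, and $U$ is not injective.

We show that, outside a set of arbitrarily small measure, the whole $W^{2,p}$
theory holds with no curvature condition and no Cordes condition. Call $X$
\emph{rectifiable} if almost all of $X$ is covered by countably many compact sets
$S$, each admitting a bi-Lipschitz embedding $\varphi:S\to\rr^k$ with
$\varphi_\#(\mu|_S)\ll\cl^k$. Here $\cl^k$ is Lebesgue measure, and $k$ may
depend on $S$.

\begin{thm}\label{t1}
Let $X$ be rectifiable. Then almost all of $X$ is covered by countably many
compact sets $K$ with the following properties. There are a ball
$\Omega\supset K$ and a harmonic map $U:\Omega\to\rr^k$ such that $U$ is
bi-Lipschitz on $K$, the measure $U_\#(\mu|_K)$ is comparable to
$\cl^k|_{U(K)}$, and the matrix $g^{ab}=DU_a\cdot DU_b$ is continuous and
positive definite on $K$. Moreover, let $1<p<\infty$ and let $O$ be open, with
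$K\subset O\subseteq\Omega$.

{\rm(i)} If $\Delta u=f$ in $O$ and
$N(u,f):=\|u\|_{L^1(O)}+\|f\|_{L^p(O)}<\infty$, then there is
$v\in W^{2,p}(\rr^k)$ such that $\|v\|_{W^{2,p}(\rr^k)}\le CN(u,f)$ and
\begin{equation}\label{1.3}
u=v\circ U,\qquad f=\sum_{a,b=1}^kg^{ab}\,(\partial_a\partial_bv)\circ U
\qquad\text{almost everywhere on }K.
\end{equation}

{\rm(ii)} If in addition $p>\max\{k,Q/2\}$, then for every $x\in K$ there is
$\xi\in\rr^k$ such that $|\xi|\le CN(u,f)$ and, for all $y\in X$ with
$d(x,y)<1/C$,
$$|u(y)-u(x)-\xi\cdot(U(y)-U(x))|\le CN(u,f)\,d(x,y)^{2-k/p}.$$
For such $x$ and $y$ one also has $|u(y)-u(x)|\le CN(u,f)\,d(x,y)$.

{\rm(iii)} Conversely, if $p\ge2$ and $v\in W^{2,p}(\rr^k)$, then there is
$u\in N^{1,2}_0(\Omega)$ such that $u=v\circ U$ almost everywhere on $K$ and
$\|\Delta u\|_{L^p(\Omega)}\le C\|v\|_{W^{2,p}(\rr^k)}$.

The constant $C$ depends only on $X$, $D$, $(K,U)$, $O$ and $p$.
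\end{thm}

The sets $K$ and the maps $U$ do not depend on $u$, $f$ or $p$. We call the pairs
$(K,U)$ \emph{harmonic charts}; the precise definition is in Subsection 2.2. If
$\mu$ is Ahlfors regular, the range of $p$ in (ii) is that of Theorem \ref{t0}.
The price for dropping \eqref{1.2} is that $K$ may have empty interior, and that
we have no effective bound for $C$.

The second result extends the differentiability theorems of Alexandrov and of
Calder\'on and Zygmund \cite{cz}.

\begin{thm}\label{t2}
Let $(K,U)$ be a harmonic chart, and let $\Delta u=\sigma$ in an open set $O$,
where $\sigma$ is a signed Radon measure. For almost every $x\in K\cap O$ there
is a polynomial $\pi_x$ on $\rr^k$ of degree at most two such that, as $r\to0$,
\begin{equation}\label{1.4}
\fint_{B(x,r)}|u-\pi_x\circ U|\,d\mu=o(r^2),\qquad
\frac{d\sigma}{d\mu}(x)=\sum_{a,b=1}^kg^{ab}(x)\,\partial_a\partial_b\pi_x.
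\end{equation}
If $\sigma=f\mu$ with $f\in L^p_\loc(O)$ and $p>Q/2$, then also
\begin{equation}\label{1.5}
\sup_{B(x,r)}|u-\pi_x\circ U|=o(r^2),\qquad
\fint_{B(x,r)}|Du-D(\pi_x\circ U)|^2\,d\mu=o(r^2).
\end{equation}
\end{thm}

Rectifiability is exactly the right hypothesis: it follows from the
representation $u=v\circ U$ even if the coordinates are not assumed to be
bi-Lipschitz or harmonic.

\begin{thm}\label{t3}
Let $K$ be a compact subset of a ball $\Omega$, and let $\varphi:K\to\rr^k$ be
Lipschitz with $\varphi_\#(\mu|_K)\ll\cl^k$. Let $\max\{k,Q/2\}<p<\infty$.
Suppose that every $u\in N^{1,2}_0(\Omega)$ with $\Delta u\in L^p(\Omega)$ agrees
almost everywhere on $K$ with $v\circ\varphi$ for some $v\in W^{2,p}(\rr^k)$.
Then almost all of $K$ is covered by countably many compact sets on which
$\varphi$ is bi-Lipschitz.
\end{thm}

By \cite{dmr}, the condition $\varphi_\#(\mu|_K)\ll\cl^k$ holds in every Cheeger
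chart.

The main difficulty in Theorem \ref{t1} is that $g$ is under control only on $K$,
so there is no open set on which a nondivergence theory could be applied.
Instead, we approximate $u$ by a Euclidean harmonic function on each Whitney ball
of the complement of $U(K)$, and glue these functions together. Affine functions
of $U$ are exact solutions. For this reason the gluing error involves only $f$
and a \emph{small} multiple of a second order maximal function of $u$, and the
latter can be absorbed by means of the Euclidean Calder\'on-Zygmund inequality.

Several ingredients are borrowed. Comparison with harmonic coordinates in place
of affine functions is the method of Avellaneda and Lin \cite{al}, and the
derivation of $W^{2,p}$ bounds from closeness to a model equation is in the
spirit of Caffarelli \cite{ca}. Our maximal function is a variant of those in
\cite{ds}. Blowing up through the image of a harmonic map was used by Hino
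\cite{hi}; see also \cite{cm}. Lemma \ref{l2.2} is a form of Cheeger's asymptotic
harmonicity \cite{ch}, and Proposition \ref{p3.3} is a form of partial balayage
\cite{gs}.

Section 2 collects the basic estimates and constructs the harmonic charts.
Theorems \ref{t1} and \ref{t2} are proved in Section 3, and Theorem \ref{t3} in
Section 4. Section 5 gives some applications.

We end with some conventions. Balls in $X$ are denoted by $B$ and have radius
less than $\frac1{10}\diam X$. Balls in $\rr^k$ are denoted by $\bb$. The symbols
$\nabla$, $\Delta_0$ and $\cm$ stand for the Euclidean gradient, Laplacian and
Hardy-Littlewood maximal operator, and
$g:\nabla^2v=\sum g^{ab}\partial_a\partial_bv$. The value of $C$ may change at
each occurrence.

\section{Preliminaries}

\subsection{The Poisson equation in metric spaces}

We use the following standard facts; see \cite{bb,ch,hak}. The operator $D$ is
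local and obeys the Leibniz and chain rules. The space $N^{1,2}(X)$ is a Hilbert
space for the norm $(\|u\|_2^2+\|Du\|_2^2)^{1/2}$. On a ball $B$ of radius $r$,
$$\|u-u_B\|_{L^2(B)}\le Cr\|Du\|_{L^2(B)},\qquad
\|w\|_{L^2(B)}\le Cr\|Dw\|_{L^2(B)}\quad\text{for }w\in N^{1,2}_0(B).$$
The \emph{harmonic replacement} of $u$ in $B$ is the harmonic function $h$ on $B$
with $u-h\in N^{1,2}_0(B)$. We denote by $G_B\psi\in N^{1,2}_0(B)$ the solution
of $-\Delta G_B\psi=\psi$ in $B$.

Lipschitz functions with compact support in $B$ are dense in $N^{1,2}_0(B)$. By
truncating an approximating sequence, we see that if $u\in N^{1,2}(B)$ and
$\Delta u=\sigma$ in $B$, then
\begin{equation}\label{2.1}
\Big|\int_BDu\cdot D\phi\,d\mu\Big|\le\|\phi\|_{L^\infty}|\sigma|(B)
\qquad\text{for all bounded }\phi\in N^{1,2}_0(B).
\end{equation}
In the same way, \eqref{1.1} holds for such $\phi$ if $\sigma=f\mu$ with
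$f\in L^1(B)$.

\begin{lem}\label{l2.1}
Let $B$ be a ball of radius $r$, and let $p>Q/2$ and $q=Q/(Q-1)$. There are $C>0$
and $\alpha\in(0,1)$, independent of $B$, such that the following hold.

{\rm(i)} If $\Delta w=f$ in $B$, then $w$ is continuous and
$$\sup_{\frac12B}|w|+r^\alpha[w]_{C^\alpha(\frac12B)}
\le C\fint_B|w|\,d\mu+Cr^2\Big(\fint_B|f|^p\,d\mu\Big)^{1/p},$$
provided that the right-hand side is finite.

{\rm(ii)} $\sup_B|G_B\psi|\le Cr^2(\fint_B|\psi|^p\,d\mu)^{1/p}$ for
$\psi\in L^p(B)$.

{\rm(iii)} If $w\in N^{1,2}_0(B)$ and $\Delta w=\sigma$ in $B$, then
$(\fint_B|w|^q\,d\mu)^{1/q}\le Cr^2|\sigma|(B)/\mu(B)$.
\end{lem}

\begin{proof}
Parts (i) and (ii) are the De Giorgi-Moser estimates; see
\cite[Theorems 4.1, 5.4 and 5.13]{bm} and \cite[Chapter 8]{bb}. For bounded
$\psi$, we have $\int w\psi\,d\mu=\int Dw\cdot DG_B\psi\,d\mu$. Hence (iii)
follows by duality from \eqref{2.1} and from (ii) with $p=Q$.
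\end{proof}

Let $U:\Omega\to\rr^k$ be harmonic and let $v\in C^2(\rr^k)$. Testing the
equation for $U_a$ with $\phi\,(\partial_av)\circ U$ and summing over $a$, we get
\begin{equation}\label{2.2}
\Delta(v\circ U)=g:(\nabla^2v)\circ U\quad\text{in }\Omega,
\qquad g^{ab}=DU_a\cdot DU_b\in L^1_\loc(\Omega).
\end{equation}

\subsection{Harmonic charts}

Let $K$ be a compact subset of a ball $\Omega$, let $U\in N^{1,2}(\Omega;\rr^k)$
be harmonic, and put $\nu=U_\#(\mu|_\Omega)$. We call $(K,U)$ a \emph{harmonic
chart} if $g$ has a representative that is continuous and positive definite on
$K$, and there are $L\ge1$ and a continuous function $\theta:K\to(0,\infty)$ such
that
\begin{enumerate}
\item[(H1)] $L^{-1}d(x,y)\le|U(x)-U(y)|\le Ld(x,y)$ for all $x\in K$ and
$y\in\Omega$;
\item[(H2)] $|\nu-\theta(x)\cl^k|(\bb(U(x),r))=o(r^k)$ and
$\fint_{B(x,r)}|g-g(x)|\,d\mu=o(1)$;
\item[(H3)] $d(y,y')\le L|U(y)-U(y')|+o(r)$ for all $y,y'\in B(x,r)$.
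\end{enumerate}
In (H2) and (H3), the errors are required to be uniform in $x\in K$ as $r\to0$.

These properties pass to compact subsets of $K$. Put $V(z,r)=U^{-1}(\bb(z,r))$.
For $x\in K$, $z=U(x)$ and small $r$, (H1) and (H2) give
\begin{equation}\label{2.3}
B(x,r/L)\subseteq V(z,r)\subseteq B(x,Lr),\qquad
C^{-1}r^k\le\mu(B(x,r))\le Cr^k.
\end{equation}
They also show that $U^{-1}(U(K))=K$, and that $U_\#(\mu|_K)=\nu|_{U(K)}$ is
comparable to $\cl^k|_{U(K)}$.

\begin{lem}\label{l2.2}
Let $\varphi$ be Lipschitz on $X$, and let $\varphi^B$ be its harmonic
replacement in $B=B(x,r)$. Then $\fint_B|D(\varphi-\varphi^B)|^2\,d\mu\to0$ as
$r\to0$, for almost every $x$.
\end{lem}

\begin{proof}
Otherwise, the upper limit exceeds some $\ez>0$ on a bounded set $E$ of positive
outer measure. We may assume that $\varphi$ has compact support. By the
$5r$-covering lemma, there is $c>0$ with the following property. For each
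$\delta>0$ we find finitely many disjoint balls $B_i$ of radius less than
$\delta$, on which the above mean exceeds $\ez$, with $\sum\mu(B_i)\ge c$. Put
$w_\delta=\sum(\varphi-\varphi^{B_i})\chi_{B_i}$. Then
$$\int D\varphi\cdot Dw_\delta\,d\mu=\int|Dw_\delta|^2\,d\mu\ge c\ez.$$
In particular $\|Dw_\delta\|_2\le\|D\varphi\|_2$ and
$\|w_\delta\|_2\le C\delta\|D\varphi\|_2$. Thus $w_\delta\to0$ weakly in
$N^{1,2}(X)$, which contradicts the last display.
\end{proof}

\begin{prop}\label{p2.1}
If $X$ is rectifiable, then almost all of $X$ is covered by countably many
harmonic charts.
\end{prop}

\begin{proof}
Let $S$ be compact with $\mu(S)>0$, and let $\varphi:S\to\rr^k$ be
$L_0$-bi-Lipschitz with $\varphi_\#(\mu|_S)\ll\cl^k$. By exhaustion, it is enough
to find a harmonic chart with $K\subseteq S$ and $\mu(K)>0$. Extend $\varphi$ to
a Lipschitz map on $X$. For almost every $y\in S$, $\varphi(y)$ is a density
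point of $\varphi(S)$, and then $\lip(\xi\cdot\varphi)(y)\ge|\xi|/L_0$ for all
$\xi\in\rr^k$. Hence, for some $c>0$,
\begin{equation}\label{2.4}
|D(\xi\cdot\varphi)|\ge c|\xi|\quad\text{for all }\xi\in\rr^k,
\text{ almost everywhere on }S.
\end{equation}

Let $\eta>0$ be small. Apply Lemma \ref{l2.2} at a density point of $S$. We
obtain a ball $B$ such that $U=\varphi^B$ satisfies $|D(U-\varphi)|<\eta$ on a
subset of $S\cap B$ of positive measure. By the Lebesgue differentiation theorem,
this subset contains a compact set $S_1$ of positive measure such that, for some
$r_1>2\diam S_1$,
$$B(y,r_1)\subseteq B,\qquad\fint_{B(y,r)}|D(U-\varphi)|^2\,d\mu\le\eta^2
\qquad\text{for }y\in S_1,\ 0<r\le r_1.$$
The Poincar\'e inequality and the usual telescoping argument show that
$U-\varphi$ is $C\eta$-Lipschitz on $S_1$. Fix $\eta$ so small that $U$ is
bi-Lipschitz on $S_1$ and that, by \eqref{2.4}, $g$ is positive definite almost
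everywhere on $S_1$. Since $U\circ\varphi^{-1}$ is bi-Lipschitz on
$\varphi(S_1)$, we have $U_\#(\mu|_{S_1})=\vartheta\cl^k$ for some
$\vartheta\in L^1(\rr^k)$. The function $\theta=\vartheta\circ U$ is positive and
finite almost everywhere on $S_1$. Moreover, the Poincar\'e inequality and Lemma
\ref{l2.1}(i) give
\begin{equation}\label{2.5}
|U(y')-U(y)|\le Cd(y,y')\qquad\text{for }y\in S_1,\ y'\in B(y,r_1/2).
\end{equation}

For almost every $x\in S_1$, the three quantities
$$\frac{\mu(B(x,r)\setminus S_1)}{\mu(B(x,r))},\qquad
\fint_{\bb(U(x),r)}|\vartheta-\theta(x)|\,d\cl^k,\qquad
\fint_{B(x,r)}|g-g(x)|\,d\mu$$
tend to zero with $r$. By the theorems of Egorov (along dyadic radii) and Lusin,
they do so uniformly on a compact set $K\subseteq S_1$ of positive measure, on
which $\theta$ and $g$ are continuous and positive.

By doubling, if $x\in K$, every point of $B(x,r)$ lies within distance $o(r)$ of
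$S_1$. Together with \eqref{2.5} and the bi-Lipschitz property on $S_1$, this
gives (H3). From (H3) with $y'=x$ and from \eqref{2.5}, we get the inequalities
in (H1) whenever $d(x,y)$ is small, after increasing $L$. So (H1) holds once we
take for $\Omega$ a small ball centered at a density point of $K$, and replace
$K$ by its intersection with the closure of $\frac12\Omega$. Finally, for small
$r$,
$$|\nu-\vartheta\cl^k|(\bb(U(x),r))\le\mu(B(x,Lr)\setminus S_1)
=o\big(\mu(B(x,Lr)\cap S_1)\big)=o(r^k).$$
This gives (H2), and completes the proof of Proposition \ref{p2.1}.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}

We first reduce the theorems to four propositions. The first one is the main
estimate. The next two allow us to pass from equality on a set of positive
measure to pointwise information, and the last one is an extension result. In
this section, $(K,U)$ is a harmonic chart.

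\begin{prop}\label{p3.1}
Let $1<p<\infty$, let $K\subset O\subseteq\Omega$ with $O$ open, and let
$\Delta u=f$ in $O$ with $N(u,f)<\infty$. Then $u=v\circ U$ almost everywhere on
$K$, for some $v$ with $\|v\|_{W^{2,p}(\rr^k)}\le CN(u,f)$. If
$p>\max\{k,Q/2\}$, the estimates of Theorem \ref{t1}{\rm(ii)} hold.
\end{prop}

\begin{prop}\label{p3.2}
Let $\Delta w=\sigma$ in an open set. Then for almost every $x\in\{w=0\}$,
$$\fint_{B(x,r)}|w|\,d\mu=o(r^2)\qquad\text{and}\qquad
\frac{d\sigma}{d\mu}(x)=0.$$
\end{prop}

\begin{prop}\label{p3.3}
Let $u\in N^{1,2}(B)$ and $\Delta u=\sigma$ in a ball $B$. For each $\lambda>0$
there is $u_\lambda\in N^{1,2}(B)$ such that
$\|\Delta u_\lambda\|_{L^\infty(B)}\le\lambda$ and
$\mu(\{u_\lambda\ne u\})\le|\sigma|(B)/\lambda$.
\end{prop}

\begin{prop}\label{p3.4}
Let $2\le p<\infty$ and $v\in W^{2,p}(\rr^k)$. There is $f$ with
$\|f\|_{L^p(\Omega)}\le C\|v\|_{W^{2,p}(\rr^k)}$ such that $-G_\Omega f=v\circ U$
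almost everywhere on $K$.
\end{prop}

\begin{proof}[Proofs of Theorems \ref{t1} and \ref{t2}]
Recall the Lusin property of Sobolev functions \cite{cz}, \cite[Section 3.10]{z}:
outside a set of arbitrarily small measure, a function in $W^{2,p}(\rr^k)$ and
its derivatives up to order two agree with a $C^2$ function and its derivatives.
Suppose that $u=\tilde v\circ U$ on a measurable set $E\subseteq K\cap O$, where
$\tilde v\in C^2(\rr^k)$ and $\Delta u=\sigma$ in $O$. By \eqref{2.2},
Proposition \ref{p3.2} applies to $u-\tilde v\circ U$. In view of (H1), it gives
\eqref{1.4} at almost every $x\in E$, with $\pi_x$ the second order Taylor
polynomial of $\tilde v$ at $U(x)$.

In particular, the first identity in \eqref{1.3} implies the second. Theorem
\ref{t1} now follows from Propositions \ref{p2.1}, \ref{p3.1} and \ref{p3.4}.

For Theorem \ref{t2}, take a ball $B\subset\subset O\cap\Omega$. Apply
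Proposition \ref{p3.1}, with $p=2$, to the functions $u_\lambda$ of Proposition
\ref{p3.3} and to compact subsets of $K\cap B$. Letting $\lambda\to\infty$, we
see that countably many sets $E$ as above cover almost all of $K\cap B$. This
proves \eqref{1.4}.

Suppose that $\sigma=f\mu$ with $f\in L^p_\loc$ and $p>Q/2$. Let $x$ satisfy
\eqref{1.4} and be a Lebesgue point of $|f|^p$. Put $w=u-\pi_x\circ U$, and let
$\ell$ be the affine part of $\pi_x$ at $U(x)$. Lemma \ref{l2.1}(i), applied to
$u-\ell\circ U$ and to $U-U(x)$, shows that
$[w]_{C^\alpha(B(x,2r))}=O(r^{2-\alpha})$. Together with \eqref{1.4} and
doubling, this gives $\sup_{B(x,r)}|w|=o(r^2)$. By \eqref{2.2} and (H2), the
means of $|\Delta w|$ over $B(x,r)$ are bounded. Testing the equation with
$\phi^2w$, where $\phi$ is a cut-off function, we obtain
$$\fint_{B(x,r/2)}|Dw|^2\,d\mu\le\frac C{r^2}\sup_{B(x,r)}w^2
+C\sup_{B(x,r)}|w|\fint_{B(x,r)}|\Delta w|\,d\mu=o(r^2).$$
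This proves \eqref{1.5}.
\end{proof}

We turn to the propositions. Fix $x_0\in K$. By composing $U$ with an affine map
and multiplying $\mu$ by a constant, we arrange that
$$U(x_0)=0,\qquad g(x_0)=I,\qquad\theta(x_0)=1.$$
This does not affect the equation $\Delta u=f$. We need the following
approximation lemma.

\begin{lem}\label{l3.1}
There is $C_1>0$ with the following property. For each $\ez>0$ there is $\rho>0$
such that, if $x\in K$, $z=U(x)$, $|z|\le\rho$ and $0<r\le\rho$, then:

{\rm(a)} $|\nu-\cl^k|(\bb(z,r))\le\ez r^k$;

{\rm(b)} if $h$ is harmonic in $B(x,8Lr)$ and $\fint_{B(x,8Lr)}|h|\,d\mu\le1$,
there is a function $H$ on $\bb(z,2r)$ such that $\Delta_0H=0$, $|H|\le C_1$, and
$|h-H\circ U|\le\ez$ on $V(z,2r)$.
\end{lem}

\begin{proof}
Part (a) follows from (H2) and the continuity of $\theta$. Let $C_1$ be the
constant in Lemma \ref{l2.1}(i) for harmonic functions. Suppose that (b) fails
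for some $\ez$ and for sequences $x_i$, $z_i\to0$, $r_i\to0$ and $h_i$. Put
$U_i=(U-z_i)/r_i$ and $V_i=V(z_i,4r_i)\subseteq B(x_i,4Lr_i)$. By Lemma
\ref{l2.1}(i) and (H3), for $y,y'\in V_i$,
$$|h_i(y)|\le C_1,\qquad|h_i(y)-h_i(y')|\le C_2|U_i(y)-U_i(y')|^\alpha+o(1).$$
The functions $H_i(\zeta)=\inf_{y\in V_i}\{h_i(y)+C_2|\zeta-U_i(y)|^\alpha\}$ are
uniformly H\"older continuous, and $H_i\circ U_i=h_i+o(1)$ on $V_i$. After
passing to a subsequence, they converge uniformly on $\bb(0,4)$ to a function
$H$. Thus
$$\sup_{V_i}|h_i-H\circ U_i|\to0.$$
By (a), the measures $r_i^{-k}(U_i)_\#\mu$ converge to $\cl^k$ in total variation
on $\bb(0,4)$. In particular, $|H|\le C_1$ there. By (H2), \eqref{2.3} and the
continuity of $g$ on $K$, we also have $r_i^{-k}\int_{V_i}|g-I|\,d\mu\to0$.

Let $\psi\in C_c^\infty(\bb(0,4))$. The function $\psi\circ U_i$ vanishes outside
$V_i$. Since $h_i$ is harmonic, \eqref{2.2} gives
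$$0=-r_i^{2-k}\int Dh_i\cdot D(\psi\circ U_i)\,d\mu
=r_i^{-k}\int_{V_i}h_i\;g:(\nabla^2\psi)\circ U_i\,d\mu
\longrightarrow\int H\Delta_0\psi\,d\cl^k.$$
Hence $\Delta_0H=0$ in $\bb(0,4)$. For large $i$, the function
$H((\cdot-z_i)/r_i)$ has the properties in (b), a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3.1}]
The set $U(K)$ is compact and $U$ is injective on $K$. By a partition of unity in
$\rr^k$, it is enough to prove the assertions on $U^{-1}(F)\subseteq K$, where
$$F=U(K)\cap\overline{\bb}(0,R)$$
and $R>0$ may depend on $x_0$, $O$ and $p$, but not on $u$.

Let $\ez\in(0,1)$ be small; it will be fixed in Step 3. Put $M=8L^2$ and
$R_1=5MR$. Choose $R$ so small that $R_1\le\rho$, where $\rho$ comes from Lemma
\ref{l3.1}, that \eqref{2.3} holds for $r\le R_1$, and that
$B(x,LR_1)\subset\subset O$ for all $x\in K$. \emph{In Steps 1--3, the constants
$C$ are independent of $\ez$, $R$, $u$ and the parameter $\delta$ below.}

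For $z\in F$ and $0<r\le R_1$, define
$$e(z,r)=\frac1{r^{k+2}}\min_\ell\int_{V(z,r)}|u-\ell\circ U|\,d\mu,\qquad
m(z,r)=\frac1{r^k}\int_{V(z,r)}|f|\,d\mu,$$
where $\ell$ runs over the affine functions on $\rr^k$. For $\delta\in(0,R)$ and
$\zeta\in\rr^k$, put
\begin{align*}
\Theta(\zeta)&=\sup\{e(z,r):\ z\in F,\ |\zeta-z|<r,\ \delta\le r\le R_1\},\\
\Phi(\zeta)&=\sup\{m(z,r):\ z\in F,\ |\zeta-z|<r\le R_1\},
\qquad\Psi=\ez\Theta+\Phi,
\end{align*}
with $\sup\emptyset=0$. The function $\Theta$ is bounded and has bounded support,
so $\|\Theta\|_p<\infty$. Since $\Phi\le C\cm(U_\#(|f|\mu|_O))$, the sublinear
map $f\mapsto\Phi$ is of weak type $(1,1)$. It is bounded on $L^\infty$ by Lemma
\ref{l3.1}(a). By interpolation,
\begin{equation}\label{3.1}
\|\Phi\|_{L^p(\rr^k)}\le C\|f\|_{L^p(O)}.
\end{equation}

{\bf Step 1. Local approximation.} Let $z\in F$ and $r\le R_1$. Let
$P\subseteq\bb(z,r)$ be a ball of radius at least $r/20$, and let
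$w\in C^2(\overline P)$. By Lemma \ref{l3.1}(a) and Taylor's formula,
$$\Big|\int_P|w|\,d\nu-\int_P|w|\,d\cl^k\Big|\le\ez r^k\sup_P|w|
\le C\ez\Big(\int_P|w|\,d\cl^k+r^{k+2}\sup_P|\nabla^2w|\Big).$$
Hence, if $\ez$ is small,
\begin{equation}\label{3.2}
\begin{aligned}
\int_P|w|\,d\cl^k&\le2\int_P|w|\,d\nu+C\ez r^{k+2}\sup_P|\nabla^2w|,\\
\int_P|w|\,d\nu&\le2\int_P|w|\,d\cl^k+C\ez r^{k+2}\sup_P|\nabla^2w|.
\end{aligned}
\end{equation}

Now let $z=U(x)\in F$ and $r\le5R$. We claim that there is a Euclidean harmonic
function $H$ on $\bb(z,2r)$ such that
\begin{equation}\label{3.3}
\frac1{r^{k+2}}\int_{V(z,r)}|u-H\circ U|\,d\mu+\ez\sup_{\bb(z,r)}|\nabla^2H|
\le C\,[\ez\,e(z,Mr)+m(z,Mr)].
\end{equation}
Indeed, let $\ell$ attain the minimum in $e(z,Mr)$. Let $h$ be the harmonic
replacement of $u-\ell\circ U$ in $B=B(x,8Lr)\subseteq V(z,Mr)$. Since $U$ is
harmonic, $\Delta(u-\ell\circ U)=f$. So Lemma \ref{l2.1}(iii) yields
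$$\fint_B|u-\ell\circ U-h|\,d\mu\le Cr^2m(z,Mr),\qquad
\fint_B|h|\,d\mu\le A:=Cr^2[e(z,Mr)+m(z,Mr)].$$
Lemma \ref{l3.1}(b) provides a harmonic function $H_0$ on $\bb(z,2r)$ with
$|H_0|\le C_1A$ and $|h-H_0\circ U|\le\ez A$ on $V(z,2r)$. Then
$|\nabla^2H_0|\le CAr^{-2}$ on $\bb(z,r)$, and $H=\ell+H_0$ satisfies
\eqref{3.3}.

{\bf Step 2. Gluing.} Put $W=\bb(0,4R)$ and
$$\tau(\zeta)=\tfrac1{10}\max\{\delta,\dist(\zeta,F)\}.$$
The function $\tau$ is $\frac1{10}$-Lipschitz. Since $0\in F$, we have
$\tau\le2R/5$ on $W$. Choose a maximal family of points $\zeta_j\in W$ for which
the balls $\bb(\zeta_j,\tau_j/5)$ are disjoint, where $\tau_j=\tau(\zeta_j)$. Put
$P_j=\bb(\zeta_j,\tau_j)$. The balls $\frac12P_j$ cover $W$, the balls $P_j$ have
bounded overlap, and $\tau_i/\tau_j\ge9/11$ if $P_i$ meets $P_j$. Take
$\chi_j\in C_c^\infty(P_j)$ such that $\sum\chi_j=1$ on $W$ and
$|\nabla^n\chi_j|\le C\tau_j^{-n}$ for $n\le2$.

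Let $z_j$ be a point of $F$ nearest to $\zeta_j$, and put $r_j=12\tau_j$. Then
$2P_j\subseteq\bb(z_j,r_j)$ and $\delta\le r_j\le5R$. Let $H_j$ be the function
given by \eqref{3.3} for $(z_j,r_j)$. By the definition of $\Psi$,
\begin{equation}\label{3.4}
\tau_j^{-k-2}\int_{U^{-1}(2P_j)}|u-H_j\circ U|\,d\mu
+\ez\sup_{2P_j}|\nabla^2H_j|\le C\inf_{2P_j}\Psi.
\end{equation}

Let $\zeta\in P_i\cap P_j$ and $P=\bb(\zeta,\min\{\tau_i,\tau_j\})$. This ball
lies in $2P_i\cap2P_j$. Comparing both $H_i\circ U$ and $H_j\circ U$ with $u$, we
deduce from \eqref{3.4} and \eqref{3.2} that
$\int_P|H_i-H_j|\,d\cl^k\le C\tau_j^{k+2}\Psi(\zeta)$. As $H_i-H_j$ is harmonic,
$$|\nabla^n(H_i-H_j)(\zeta)|\le C\tau_j^{2-n}\Psi(\zeta),\qquad n=0,1,2.$$
Define $v=\sum\chi_jH_j$. On $P_j\cap W$ we have $v-H_j=\sum_i\chi_i(H_i-H_j)$.
Therefore
\begin{equation}\label{3.5}
|v-H_j|\le C\tau_j^2\Psi\quad\text{on }P_j\cap W,\qquad
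|\Delta_0v|\le C\Psi\quad\text{on }W.
\end{equation}

By \eqref{3.5}, \eqref{3.2} with $w=H_j$, and \eqref{3.4},
$$\int_{P_j\cap W}|v|\,d\cl^k
\le2\int_{U^{-1}(P_j)}|u|\,d\mu+C\tau_j^2\int_{P_j}\Psi\,d\cl^k.$$
All the balls $P_j$ lie in $\bb(0,5R)$. Summing over $j$ and using the H\"older
inequality, we get
$$\|v\|_{L^1(W)}\le C\|u\|_{L^1(O)}+CR^{2+k-k/p}\|\Psi\|_p.$$
The interior Calder\'on-Zygmund estimate for $\Delta_0$ (see
\cite[Chapter 9]{gt}) now gives
\begin{equation}\label{3.6}
\begin{aligned}
\sum_{n=0}^2R^{n-2}\|\nabla^nv\|_{L^p(\bb(0,3R))}
&\le C\|\Delta_0v\|_{L^p(W)}+CR^{k/p-k-2}\|v\|_{L^1(W)}\\
&\le C\|\Psi\|_p+CR^{k/p-k-2}\|u\|_{L^1(O)}.
\end{aligned}
\end{equation}

{\bf Step 3. Absorption.} Let $z\in F$ and $\delta\le r\le R$. If $P_j$ meets
$\bb(z,r)$, then $\tau_j\le r/9$, and so
$P_j\subseteq\bb(z,2r)\subseteq\bb(0,3R)$. For such $j$ and any affine $\ell$, we
use \eqref{3.4}, then \eqref{3.2} with $w=H_j-\ell$, and then \eqref{3.5}. This
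yields
$$\int_{U^{-1}(P_j)}|u-\ell\circ U|\,d\mu
\le2\int_{P_j}|v-\ell|\,d\cl^k+C\tau_j^2\int_{P_j}\Psi\,d\cl^k.$$
Sum over $j$, and choose $\ell$ by the second order Poincar\'e inequality on
$\bb(z,2r)$. We obtain
$$e(z,r)\le C\fint_{\bb(z,2r)}(|\nabla^2v|+\Psi)\,d\cl^k.$$
For $R\le r\le R_1$, we simply have $e(z,r)\le R^{-k-2}\|u\|_{L^1(O)}$.
Consequently,
$$\Theta\le C\cm\big(|\nabla^2v|\chi_{\bb(0,3R)}+\Psi\big)
+R^{-k-2}\|u\|_{L^1(O)}\,\chi_{\bb(0,R+R_1)}.$$
By the maximal theorem, \eqref{3.6} and \eqref{3.1},
$$\|\Theta\|_p\le C_3\ez\|\Theta\|_p+C\|f\|_{L^p(O)}
+CR^{k/p-k-2}\|u\|_{L^1(O)},$$
where $C_3$ is independent of $\ez$, $R$ and $\delta$. We now fix $\ez$ so that
$C_3\ez\le1/2$ and \eqref{3.2} holds, and then fix $R$. From here on, $C$ may
depend on $R$. Since $\|\Theta\|_p$ is finite, we conclude that
\begin{equation}\label{3.7}
\|\Theta\|_p+\|\Psi\|_p+\|v\|_{W^{2,p}(\bb(0,3R))}\le CN(u,f),
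\qquad\text{uniformly in }\delta.
\end{equation}

{\bf Step 4. The limit $\delta\to0$.} If $P_j$ meets $F$, then
$\tau_j\le\delta/9$. Since $\nu|_F\le C\cl^k$, the estimates \eqref{3.4},
\eqref{3.5} and \eqref{3.7} give
$$\int_{U^{-1}(F)}|u-v\circ U|\,d\mu\le C\delta^2\int_{\bb(0,5R)}\Psi\,d\cl^k
\le C\delta^2N(u,f).$$
Along a sequence $\delta\to0$, the functions $v$ converge weakly in
$W^{2,p}(\bb(0,3R))$ and strongly in $L^1(\bb(0,3R))$. The limit has norm at most
$CN(u,f)$, and its composition with $U$ equals $u$ almost everywhere on
$U^{-1}(F)$. This proves the first assertion.

Finally, let $p>\max\{k,Q/2\}$ and $z=U(x)\in F$. We have $e(z,r)\le\Theta$ on
$\bb(z,r)$ as soon as $\delta\le r$. So \eqref{3.7} shows that
$e(z,r)\le CN(u,f)r^{-k/p}$ for all $r\le R$. Let $\ell_r$ attain the minimum in
$e(z,r)$. By \eqref{3.2} for affine functions, $|\nabla\ell_R|\le CN(u,f)$ and
$$\sup_{\bb(z,r)}|\ell_r-\ell_s|\le CN(u,f)r^{2-k/p}
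\qquad\text{for }r/2\le s\le r\le R.$$
Since $p>k$, we may sum over dyadic scales. Thus $\ell_r$ converges as $r\to0$ to
an affine function $\ell$, with $|\nabla\ell|\le CN(u,f)$ and
$\sup_{\bb(z,r)}|\ell_r-\ell|\le CN(u,f)r^{2-k/p}$. Lemma \ref{l2.1}(i) on
$B(x,r/L)$ and \eqref{2.3} then give
$$\sup_{B(x,r/(2L))}|u-\ell\circ U|\le CN(u,f)r^{2-k/p}.$$
This is the first estimate of Theorem \ref{t1}(ii), with $\xi=\nabla\ell$. The
second follows from (H1). The proof of Proposition \ref{p3.1} is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3.2}]
Write $B_r=B(x,r)$ and $s=\frac{d\sigma}{d\mu}(x)$. Almost every $x\in\{w=0\}$ is
a density point of this set and satisfies $|\sigma-s\mu|(B_r)=o(\mu(B_r))$. Fix
such a point, and put $\beta(r)=r^{-2}\fint_{B_r}|w|\,d\mu$. Comparing $w$ with
its harmonic replacement in $B_r$, we get from Lemma \ref{l2.1}(i) and (iii) that
$$\Big(\fint_{B_{r/2}}|w|^q\,d\mu\Big)^{1/q}\le C_xr^2(\beta(r)+1).$$
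The function $w$ vanishes outside a fraction $o(1)$ of $B_{r/2}$. By the H\"older
inequality, $\beta(r/2)\le o(1)(\beta(r)+1)$. It follows first that $\beta$ is
bounded near zero, and then that $\beta(r)\to0$.

Next, let $h$ be the harmonic replacement of $w$ in $B_r$, and put
$\omega=h-sG_{B_r}1$. Then $\Delta\omega=s$ in $B_r$. By Lemma \ref{l2.1}(iii),
$\fint_{B_r}|w-\omega|\,d\mu=o(r^2)$, and so $\fint_{B_r}|\omega|\,d\mu=o(r^2)$.
By Lemma \ref{l2.1}(i), $|\omega|\le C_xr^2$ on $B_{r/2}$. Let $0\le\phi\le1$ be
supported in $B_{r/2}$, with $\phi=1$ on $B_{r/4}$ and $|D\phi|\le C/r$. Testing
the equation for $\omega$ with $\phi^2\omega$ gives
$$\int\phi^2|D\omega|^2\,d\mu
\le C\int(\omega^2|D\phi|^2+|s\omega|\phi^2)\,d\mu=o(r^2)\mu(B_r).$$
Testing it with $\phi^2$, we find that
$|s|\,\mu(B_{r/4})\le2\|\phi D\omega\|_2\|D\phi\|_2=o(\mu(B_r))$. Hence $s=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3.3}]
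Let $w$ minimize the convex and coercive functional
$$\int_B\Big(\frac12|Dw|^2-Du\cdot Dw+\lambda|w|\Big)\,d\mu$$
over $N^{1,2}_0(B)$, and put $u_\lambda=u-w$. Comparing $w$ with $w+s\phi$ as
$s\to0$, we get $|\int Du_\lambda\cdot D\phi\,d\mu|\le\lambda\|\phi\|_{L^1}$ for
all $\phi\in N^{1,2}_0(B)$. This means that
$\|\Delta u_\lambda\|_{L^\infty(B)}\le\lambda$.

For $t>0$, let $w_t=\max\{-t,\min\{w,t\}\}$. Then $|w-sw_t|=|w|-s|w_t|$ for
$0<s<1$. Comparing $w$ with $w-sw_t$ and using \eqref{2.1}, we obtain
$$\lambda\int|w_t|\,d\mu\le\int Du\cdot Dw_t\,d\mu-\int|Dw_t|^2\,d\mu
\le t|\sigma|(B).$$
Dividing by $t$ and letting $t\to0$ gives
$\lambda\mu(\{w\ne0\})\le|\sigma|(B)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3.4}]
Put $t(\zeta)=\dist(\zeta,U(K))$. By (H1), $t\circ U$ is comparable to
$\dist(\cdot,K)$ on $\Omega$. Fix a small $t_0>0$. After multiplying $v$ by a
fixed cut-off function and expanding it in an absolutely convergent series in
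$W^{2,p}$, we may assume that $v\in C_c^\infty(\{t<t_0\})$.

We first regularize $v$ away from $U(K)$. Take balls $P_j$ of radii $\tau_j$ and
a partition of unity $\{\chi_j\}$ as in Step 2 above, but now on
$\rr^k\setminus U(K)$ and with $\tau=t/10$. Let $\eta\in C_c^\infty(\bb(0,1))$
have integral one and vanishing moments of orders one and two, and let
$\eta_\tau=\tau^{-k}\eta(\cdot/\tau)$. Define $\tilde v=v$ on $U(K)$ and
$\tilde v=\sum\chi_j(\eta_{\tau_j}*v)$ elsewhere. Since $v$ is smooth,
$\nabla^n(\tilde v-v)=O(t^{3-n})$ off $U(K)$ for $n\le2$. Hence
$\tilde v\in C^2(\rr^k)$, and $\nabla^2\tilde v=\nabla^2v$ on $U(K)$. The
construction reproduces affine functions, so the Poincar\'e inequality gives
\begin{equation}\label{3.8}
|\nabla^2\tilde v(\zeta)|\le C\fint_{\bb(\zeta,t(\zeta))}|\nabla^2v|\,d\cl^k,
\qquad\zeta\notin U(K).
\end{equation}
The function $\tilde v\circ U$ is supported in $\{\dist(\cdot,K)\le2Lt_0\}$,
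which is a compact subset of $\Omega$. Its Laplacian is
$f_0=g:(\nabla^2\tilde v)\circ U$, and $\|f_0\|_{L^p(K)}\le C\|\nabla^2v\|_p$.
Outside $K$ the function $f_0$ is only integrable, and we have to modify it.

Cover $\{0<\dist(\cdot,K)\le2Lt_0\}$ by balls $B_i=B(y_i,s_i)$ centered in this
set, where $s_i=\dist(y_i,K)/4$ and the balls $\frac15B_i$ are disjoint. The
balls $2B_i$ have bounded overlap and, as $t_0$ is small, lie in
$\Omega\setminus K$. Split the covered set into disjoint Borel sets
$E_i\subseteq B_i$. By (H2), \eqref{2.3} and doubling, $\mu(B_i)\le Cs_i^k$ and
$\fint_{B_i}|g|\,d\mu\le C$. Thus \eqref{3.8} and (H1) yield
$$\fint_{B_i}|f_0|\,d\mu\le Ca_i,\qquad
a_i:=\inf_{\bb(U(y_i),s_i/L)}\cm(|\nabla^2v|).$$
The balls $\bb(U(y_i),s_i/L)$ have bounded overlap. Indeed, let $\zeta$ lie in
one of them, and let $U(x)$ be a point of $U(K)$ nearest to $\zeta$. By (H1),
$s_i$ is comparable to $t(\zeta)$ and $d(y_i,x)\le Ct(\zeta)$. By doubling, this
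leaves a bounded number of indices $i$. Consequently,
$\sum a_i^p\mu(B_i)\le C\|\nabla^2v\|_p^p$.

For every harmonic $h\in L^1(2B_i)$, Lemma \ref{l2.1}(i) gives
$|\int_{E_i}f_0h\,d\mu|\le Ca_i\|h\|_{L^1(2B_i)}$. By the Hahn-Banach theorem,
there is $f_i$, vanishing outside $2B_i$, such that $|f_i|\le Ca_i$ and
$\int f_ih\,d\mu=\int_{E_i}f_0h\,d\mu$ for all such $h$. Put
$f=f_0\chi_K+\sum f_i$. Then $\|f\|_{L^p(\Omega)}\le C\|\nabla^2v\|_p$. If $\psi$
is bounded and vanishes outside $K$, then $G_\Omega\psi$ is bounded, and harmonic
in $\Omega\setminus K$. Therefore
$$\int\psi\,G_\Omega f\,d\mu=\int f\,G_\Omega\psi\,d\mu
=\int f_0\,G_\Omega\psi\,d\mu=-\int\psi\;\tilde v\circ U\,d\mu.$$
So $-G_\Omega f=v\circ U$ almost everywhere on $K$, which proves Proposition
\ref{p3.4}.
\end{proof}

\section{Proof of Theorem \ref{t3}}

\begin{proof}
We may assume that $K$ is the support of $\mu|_K$. Both $u$ and $v$ are
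continuous, so the identity $u=v\circ\varphi$ then holds everywhere on $K$. The
map that sends $f\in L^p(\Omega)$ to the class of a function $v$ representing
$G_\Omega f$, modulo functions vanishing on $\varphi(K)$, is linear. Its graph is
closed by Lemma \ref{l2.1}(ii). Hence $v$ can be chosen with
$\|v\|_{W^{2,p}}\le C\|f\|_{L^p(\Omega)}$.

Since $\varphi_\#(\mu|_K)\ll\cl^k$, almost every $x\in K$ has the following two
properties. First, $x$ is a density point of $K$, and $\varphi_\#(\mu|_K)$ has
finite density at $\varphi(x)$. This implies that $\mu(B(x,r))\le C_xr^k$ for
small $r$. Second, $\varphi(x)$ is a density point of $\varphi(K\cap B(x,s))$ for
every $s>0$; to see this, use a countable base of open sets. Fix such a point
$x$, and let $y\in K$ be such that $r=d(x,y)>0$ is small.

Let $\phi$ be Lipschitz and supported in $B(y,r/4)$, with $\phi=1$ on $B(y,r/8)$
and $|D\phi|\le C/r$. Put $A=B(y,r/2)\setminus\overline B(y,r/16)$. Cover the
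support of $D\phi$ by a bounded number of balls of radius $r/100$. The
Caccioppoli inequality and Lemma \ref{l2.1}(i) on these balls give
$$\Big|\int D\phi\cdot Dh\,d\mu\Big|\le Cr^{-2}\|h\|_{L^1(A)}
\qquad\text{for all harmonic }h\in L^1(A).$$
By the Hahn-Banach theorem, this functional is represented by a function $f$ that
vanishes outside $A$ and satisfies $|f|\le Cr^{-2}$. Take $h=G_\Omega\psi$, with
$\psi$ bounded and vanishing on $A$. We find that
$\int\psi\,G_\Omega f\,d\mu=\int\psi\phi\,d\mu$. Thus $u=G_\Omega f$ equals one
near $y$ and zero near $x$.

Write $u=v\circ\varphi$ on $K$, with
$\|v\|_{W^{2,p}}\le C\|f\|_{L^p(\Omega)}\le C_xr^{k/p-2}$. The $C^1$ function $v$
vanishes on a set of density one at $\varphi(x)$. So $v$ and $\nabla v$ vanish at
$\varphi(x)$, and the Morrey inequality gives
$$1=v(\varphi(y))\le C_xr^{k/p-2}|\varphi(y)-\varphi(x)|^{2-k/p}.$$
Hence $|\varphi(y)-\varphi(x)|\ge c_xd(x,y)$ for all $y\in K$ close to $x$.
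Almost all of $K$ is therefore covered by the closed sets
$$\{x\in K:\ |\varphi(y)-\varphi(x)|\ge d(x,y)/n
\ \text{ for all }y\in K\cap B(x,1/n)\},\qquad n\ge1.$$
The map $\varphi$ is bi-Lipschitz on each subset of the $n$th set that has
diameter less than $1/n$. This completes the proof of Theorem \ref{t3}.
\end{proof}

\section{Some applications}

We begin with Euclidean space. The next result shows that the Cordes condition of
\cite{oz} can be removed, and all exponents reached, at the cost of a set of
small measure.

\begin{cor}\label{c5.1}
Let $A$ be a bounded, measurable, symmetric and uniformly elliptic matrix on
$\rr^n$. Let $O$ be a bounded open set and let $\ez>0$. There are a compact set
$K\subset O$ with $\cl^n(O\setminus K)<\ez$ and a map $U$ into $\rr^n$, which
solves $\mathrm{div}(A\nabla U)=0$ near $K$ and is bi-Lipschitz on $K$, with the
following property. If $1<p<\infty$ and $u\in W^{1,2}(O)$ satisfies
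$\mathrm{div}(A\nabla u)=f\in L^p(O)$, then $u=v\circ U$ almost everywhere on
$K$, where
$$\|v\|_{W^{2,p}(\rr^n)}\le C_{A,O,\ez,p}\big(\|u\|_{L^1(O)}+\|f\|_{L^p(O)}\big).$$
\end{cor}

\begin{proof}
Take $Du=A^{1/2}\nabla u$. Every chart of positive measure has $k=n$, by
\eqref{2.3}. Choose finitely many disjoint charts $(K_i,U_i)$ in $O$ whose union
$K$ satisfies $\cl^n(O\setminus K)<\ez$. After adding constants to the maps
$U_i$, we may assume that the sets $U_i(K_i)$ are disjoint. Put $U=U_i$ near
$K_i$, and join the functions given by Theorem \ref{t1}(i) with cut-off
functions.
\end{proof}

Theorems \ref{t1} and \ref{t2} apply equally to degenerate operators with a
$2$-admissible weight, since $\rr^n$ with such a weight is rectifiable.

Next, the coordinates of one harmonic chart are solutions to which the theorems
apply in any other chart. This gives $X$ an atlas of second order.

\begin{cor}\label{c5.2}
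Let $(K,U)$ and $(K',U')$ be harmonic charts. For each $p\in(1,\infty)$, the
transition map $U'\circ U^{-1}$ agrees almost everywhere on $U(K\cap K')$ with a
map of class $W^{2,p}$. In particular, it agrees with a $C^2$ map outside a set
of arbitrarily small measure.
\end{cor}

\begin{proof}
Apply Proposition \ref{p3.1} to the components of $U'$ in the chart
$(K\cap K',U)$, and then use the Lusin property.
\end{proof}

Eigenfunctions of $\Delta$, and the functions $T_t\phi$ with $\phi\in L^2(X)$ and
$t>0$, have locally bounded Laplacian. By Theorem \ref{t2}, they are twice
differentiable almost everywhere in this atlas, in the strong sense \eqref{1.5}.
On Ricci limit spaces, an atlas of second order and the weak second order
differentiability of eigenfunctions were obtained in \cite{ho}. Our results show
that the lower Ricci bound is not needed for either conclusion, once the space is
known to be rectifiable and to satisfy the doubling and Poincar\'e inequalities.
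For example, both hold on a closed Lipschitz manifold with a Riemannian metric
that is merely bounded, measurable and uniformly positive.

Finally, let $X$ be a compact $\mathrm{RCD}(\kappa,N)$ space with $N<\infty$. It
satisfies our standing assumptions, and it is rectifiable by \cite{mn,km}. So
Theorem \ref{t1} gives a $W^{2,p}$ estimate on its harmonic charts for every
$p\in(1,\infty)$, in contrast with the negative result of \cite{dn}. The function
$d(x_0,\cdot)^2$ has a measure-valued Laplacian \cite{g1}. By Theorem \ref{t2},
it has the second order expansion \eqref{1.4} at almost every point.

\end{document}
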